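\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Asymptotic stability of toroidal plasma equilibria]
{Asymptotic stability of toroidal equilibria of the compressible ideal MHD equations with friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compressible ideal MHD equations with friction in a solid torus with a perfectly conducting wall. The reference state is an axisymmetric equilibrium of any size which has one magnetic axis and satisfies the strict energy principle for axisymmetric displacements. We first show that every nearby distribution of mass and magnetic fluxes is carried by a smooth, locally unique equilibrium. We then prove that small axisymmetric perturbations generate global smooth solutions, which converge exponentially to the equilibrium selected by their initial mass and fluxes. This justifies, near stable tokamak equilibria, the relaxation process of Kruskal and Kulsrud. The proof combines energy estimates weighted by the stationary state with a Nash--Moser iteration.
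\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A perfectly conducting plasma which loses momentum by friction is governed by
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho u)=0,\\
&\rho(\pa_tu+u\cdot\nabla u)+\nabla p(\rho)=(\nabla\times B)\times B-\nu\rho u,\\
&\pa_tB=\nabla\times(u\times B),\qquad \nabla\cdot B=0.
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho>0$, the velocity $u$ and the magnetic field $B$. The pressure $p$ is smooth with $p'>0$, and $\nu>0$ is an arbitrary constant. Let $(r,\varphi,x_3)$ be cylindrical coordinates. The plasma fills the solid torus $\Omega$ swept out by a smooth, bounded, simply connected domain $\Sigma$ whose closure lies in the half-plane $r>0$. We impose
\begin{equation}\label{data}
u\cdot n=B\cdot n=0\ \text{ on }\pa\Omega,\qquad [\rho,u,B]|_{t=0}=[\rho_0,u_0,B_0].
\end{equation}
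All fields are axisymmetric, and both $u$ and $B$ may have toroidal components. The data are called \emph{compatible} if $\pa_t^ju|_{t=0}$, computed from \eqref{mhd}, is tangent to $\pa\Omega$ for every $j\ge0$.

By a \emph{state} we mean a smooth axisymmetric pair $[\rho,B]$ on $\overline\Omega$ with $\rho>0$, $\nabla\cdot B=0$ and $B\cdot n=0$. Its flux function $\psi$ is defined by
\[
B=r^{-1}(-\pa_3\psi\,e_r+\pa_r\psi\,e_3)+B_\varphi e_\varphi,\qquad \psi|_{\pa\Sigma}=0.
\]
We fix a state $[\rho_{st},B_{st}]$ which solves the stationary equation
\begin{equation}\label{stat}
\nabla p(\rho)=(\nabla\times B)\times B.
\end{equation}
With $P=p(\rho)+\frac12|B|^2$, define
\begin{equation}\label{Q}
\begin{aligned}
Q(\xi)=\int_\Omega\Big\{&|B\cdot\nabla\xi-B\,\nabla\cdot\xi|^2+\rho p'(\rho)(\nabla\cdot\xi)^2\\
&+2(\xi\cdot\nabla P)\nabla\cdot\xi+\nabla^2P(\xi,\xi)\Big\}dx.
\end{aligned}
\end{equation}
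At the stationary state this form, written $Q_{st}$, is twice the potential energy $\delta W$ of Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK}. It vanishes on the space $\cK_{st}$ of displacements $f_1B_{st}+f_2re_\varphi$, where $f_1,f_2$ are smooth and constant on the level sets of $\psi_{st}$. Such displacements change neither $\rho$ nor $B$. We make two assumptions.

\smallskip
\noindent\textbf{(H1)} $\psi_{st}$ has exactly one critical point in $\overline\Sigma$, and it is nondegenerate.

\noindent\textbf{(H2)} There is $c_0>0$ such that $Q_{st}(\xi)\ge c_0\operatorname{dist}_{L^2}(\xi,\cK_{st})^2$ for all smooth axisymmetric $\xi$ tangent to $\pa\Omega$.
\smallskip

Condition (H1) describes nested magnetic surfaces around one magnetic axis. Condition (H2) is the strict energy principle. It is close to being necessary: if $Q_{st}$ takes a negative value, the spectral theorem gives exponentially growing solutions of the linearized equations for every $\nu$. Proposition \ref{example} verifies both conditions for a family of tokamak equilibria with arbitrary toroidal field.

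System \eqref{mhd} has infinitely many conserved quantities, so a perturbed solution will in general not return to $[\rho_{st},B_{st}]$. To describe them, let $D$ be the unit disc and $\pa_\theta=y_1\pa_{y_2}-y_2\pa_{y_1}$. A \emph{configuration} is an orientation-preserving diffeomorphism $\eta:\overline D\times(\R/2\pi\mathbb Z)\to\overline\Omega$ with $\eta(y,\phi)=R_\phi\eta(y,0)$, where $R_\phi$ is the rotation about the $x_3$-axis. A \emph{profile} is a triple $\Gamma=(\mu,a,b)$ made of a constant $\mu>0$ and two smooth radial functions on $\overline D$. A state has profile $\Gamma$ if, for some configuration,
\begin{equation}\label{frozen}
\rho\circ\eta=\frac{\mu}{\det\nabla\eta},\qquad \frac B\rho\circ\eta=X\eta,\qquad X=a\,\pa_\theta+b\,\pa_\phi.
\end{equation}
Then $2\pi^2\mu$ is the total mass, $|y|^2$ is the fraction of it inside a magnetic surface, and $a,b$ are the mean angular speeds of $B/\rho$ on that surface. So the state determines $\Gamma$, which records the poloidal and toroidal fluxes as functions of the enclosed mass. Every state near $[\rho_{st},B_{st}]$ has a profile (Lemma \ref{coord}). Let $\Gamma_{st}$ be that of the stationary state.

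\begin{theorem}\label{thm1}
Assume {\rm(H1)} and {\rm(H2)}. For every profile $\Gamma$ in a $C^\infty$ neighborhood of $\Gamma_{st}$, there is a state $[\rho_\Gamma,B_\Gamma]$ with profile $\Gamma$ which solves \eqref{stat}. It tends to $[\rho_{st},B_{st}]$ in $C^\infty(\overline\Omega)$ as $\Gamma\to\Gamma_{st}$. In a fixed $C^\infty$ neighborhood of $[\rho_{st},B_{st}]$, no other state with profile $\Gamma$ solves \eqref{stat}.
\end{theorem}

Kruskal and Kulsrud \cite{KK} argued in 1958 that a perfectly conducting toroidal plasma whose motion is damped should settle into an equilibrium determined by its mass and fluxes. Arnold \cite{Arnold} and Moffatt \cite{Moffatt} proposed the same process, now called magnetic relaxation, for general topologies. Relaxation by friction is also used to compute equilibria \cite{CS}. In axisymmetry, the stationary problem with prescribed profile is the nonlocal equation of Grad, Hu and Stevens \cite{GHS}. Laurence and Stredulinsky \cite{LS} studied variational solutions of model equations of this kind. Choffrut and \v Sver\'ak \cite{ChS} solved a related problem by the Nash--Moser method, for planar Euler flows in an annulus without stagnation points.

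Convergence of the relaxation process has been proved in simpler geometries. For incompressible MHD with friction, stability near constant fields was studied by Wu, Wu and Xu \cite{WWX} and by Jo, Kim and Lee \cite{JKL}; see also \cite{FGZ}. The question of other stationary backgrounds is raised in \cite{JKL}. For Moffatt's model without inertia, Beekie, Friedlander and Vicol \cite{BFV} proved stability of a constant planar field. Mohammadkhani and Nguyen \cite{MN} treated a class of shear fields in a channel and a class of translation-invariant fields in cylinders. Kim \cite{Kim} studied compressible relaxation in planar symmetry, and Ciampa and Luc\`a \cite{CL} obtained relaxing solutions by a stable manifold method. In the negative direction, Enciso and Peralta-Salas \cite{EP} found a locally generic set of nonsymmetric fields in toroidal domains which are not topologically equivalent to any equilibrium. Local existence for ideal compressible MHD with a conducting wall is due to Yanagisawa and Matsumura \cite{YM}.

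To our knowledge, no asymptotic stability theorem was available for a perfectly conducting plasma confined in a torus. Our main result provides one, with no smallness assumption on the current, the pressure gradient or the curvature.

\begin{theorem}\label{thm2}
Assume {\rm(H1)} and {\rm(H2)}, and let $\nu>0$. There are $K\in\mathbb N$, $\varepsilon_0>0$ and $\lambda>0$ with the following property. Let $[\rho_0,B_0]$ be a state and $u_0$ a smooth axisymmetric field such that the data are compatible and
\[
\|[\rho_0-\rho_{st},u_0,B_0-B_{st}]\|_{C^K(\overline\Omega)}\le\varepsilon_0.
\]
Then \eqref{mhd}--\eqref{data} has a unique solution in $C^\infty([0,\infty)\times\overline\Omega)$. If $\Gamma$ is the profile of $[\rho_0,B_0]$, then for every $k$
\begin{equation}\label{decay}
\|[\rho(t)-\rho_\Gamma,u(t),B(t)-B_\Gamma]\|_{C^k(\overline\Omega)}\le C_ke^{-\lambda t},\qquad t\ge0.
\end{equation}
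The constants $C_k$ depend on the data, and each tends to zero as the data tend to $[\rho_{st},0,B_{st}]$ in $C^\infty$.
\end{theorem}

In particular, neither shocks nor current sheets form. The limit does not depend on $u_0$ or $\nu$, and a diffeomorphism carries the initial magnetic lines to the final ones. Nonsymmetric perturbations and equilibria with separatrices are not covered.

One step of the proof resembles an idea used by Liu and Zhu \cite{LZ} for the Euler--Maxwell system with friction. There the highest derivatives of the field are not dissipated, so their coupling with the velocity cannot be absorbed. Liu and Zhu cancel it by placing the stationary density as a weight in the energy at every order. The dissipation is more degenerate for \eqref{mhd}, because $Q$ controls only the divergence of a displacement and its derivative along $B$. The coupling terms are also large. We use two matrix weights, taken from the kinetic energy and from \eqref{Q} in flux coordinates. They cancel the coupling between the velocity and the fields at every order.

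What remains are commutators with the weights and a term at the wall. We make them of lower order by counting $\pa_t$, $\pa_\theta$ and $\nabla_y$ as derivatives of orders $1$, $2$ and $9$. Trading space derivatives for time derivatives is in the spirit of Peng \cite{Peng}. The resulting estimate loses derivatives of the coefficients, and we close it by a Nash--Moser iteration. Such iterations in anisotropic spaces were used for local problems in MHD by Trakhinin \cite{Trakhinin}. The infinite-dimensional kernel is handled by approximate inverses, as in Zehnder \cite{Zehnder}.

Throughout, $C$ is a positive constant which may change from line to line, and $f\sim g$ means $C^{-1}g\le f\le Cg$. The norm and inner product of $L^2(D)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$, and $y^\perp=(-y_2,y_1)$. A smooth function on $t\ge0$ is \emph{flat} if it vanishes to infinite order at $t=0$. Flat functions are extended by zero to $t<0$.

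Section 2 introduces Lagrangian variables and proves the weighted estimates for the linearized system. Section 3 constructs the stationary solutions and gives examples. Section 4 proves Theorem \ref{thm2} and the uniqueness in Theorem \ref{thm1}.

\section{Stability of the linearized system}

\subsection{Reformulation of the problem}

\begin{lemma}\label{coord}
Every state near $[\rho_{st},B_{st}]$ has a profile, and $a$ does not vanish on $\overline D$. The profile and the configuration in \eqref{frozen} can be chosen to depend continuously on the state in $C^\infty$.
\end{lemma}

\begin{proof}
Let $\bar f$ be the mean of $f$ over circles centered at the origin. The function $If(y)=\frac1{2\pi}\int_0^{2\pi}sf(e^{is}y)\,ds$ is smooth if $f$ is, and $\pa_\theta If=f-\bar f$.

By (H1), the Morse lemma and a gradient-like flow give coordinates $y\in\overline D$ on $\overline\Sigma$ in which $\psi$ is a nonzero multiple of $1-|y|^2$. By the Morse lemma with parameters, they can be chosen continuously in $\psi$. Write the mass element as $\varrho(y)\,dy\,d\varphi$. The map $y\mapsto e^{iI(\varrho/\bar\varrho)}y$ has Jacobian $\varrho/\bar\varrho$, so it replaces $\varrho$ by $\bar\varrho$. Next put $m(y)=\int_0^1\bar\varrho(\sqrt s\,y)\,ds$ and $\mu=m|_{\pa D}$. The map $y\mapsto(m(y)/\mu)^{1/2}y$ replaces $\bar\varrho$ by $\mu$.

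Now $\psi$ is radial and still satisfies (H1). Hence the poloidal part of $B/\rho$ is $\pm\mu^{-1}\nabla^\perp\psi\cdot\nabla=a\pa_\theta$, with $a$ smooth, radial and nowhere zero. If the toroidal part is $b_0(y)\pa_\varphi$, the angle $\phi=\varphi-a^{-1}Ib_0$ gives \eqref{frozen} with $b=\bar b_0$. A reflection of $y$ fixes the orientation if necessary.
\end{proof}

Let $\eta_{st}$ be the configuration of the stationary state. We restrict all quantities to $\phi=0$. Then $\pa_\phi$ acts as $e_3\times{}$ on vectors in $\R^3$ and as zero on scalars, and
\[
A:=\nabla\eta=(\pa_{y_1}\eta,\pa_{y_2}\eta,e_3\times\eta).
\]
Given $\Gamma$ and a family of configurations $\eta(t)$, define $\rho,B$ by \eqref{frozen} and $u$ by $u\circ\eta=\pa_t\eta$. The field $X$ is divergence free and tangent to the boundary. So the boundary conditions and all equations in \eqref{mhd} except the second hold automatically. The second becomes Newcomb's Lagrangian equation \cite{Newcomb}
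\begin{equation}\label{lag}
\cF(\eta):=\pa_t^2\eta+\nu\pa_t\eta+\cS(\eta)=0,\qquad \cS(\eta):=-XB+\rho^{-1}\nabla_xP.
\end{equation}

We write variations of $\eta$ as $\xi=A\zeta$, with $\zeta=(\zeta',\zeta^3):\overline D\to\R^2\times\R$. We call $\zeta$ \emph{tangent} if $y\cdot\zeta'=0$ on $\pa D$, which means that $\xi$ is tangent to the wall. Set
\[
T\zeta=(\pa_\theta\zeta'-\zeta'^\perp,\pa_\theta\zeta^3),\qquad \cD\zeta=(\zeta,T\zeta,\dv\zeta')\in\R^7.
\]
Thus $T$ is the Lie derivative along $\pa_\theta$, and on scalars we let $T=\pa_\theta$. The formal adjoint $\cD^*$ satisfies $\la\cD^*g,z\ra=\la g,\cD z\ra$ for smooth $g$ and tangent $z$.

Let $\cK$ be the space of fields $k=(\alpha y^\perp,\beta)$ with $\alpha,\beta$ smooth and radial. The $L^2$-orthogonal projection of a smooth field onto $\cK$ is
\[
\Pi\zeta(y)=\int_{O(2)}\big((\det R)R^{-1}\zeta'(Ry),\ \zeta^3(Ry)\big)\,dR.
\]
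It commutes with $\Delta=\Delta_y$. Moreover $T\Pi=\Pi T=0$ and $\cD\Pi\zeta=(\Pi\zeta,0,0)$. We write $\zeta^\sharp=\zeta-\Pi\zeta$. Each $k\in\cK$ generates a relabeling
\[
g_k(y,\phi)=(e^{i\alpha(y)}y,\ \phi+\beta(y)),\qquad g_{k+k'}=g_k\circ g_{k'}.
\]
It preserves $X$ and $dy\,d\phi$, so $\eta$ and $\eta\circ g_k$ define the same state.

\begin{lemma}\label{linz}
Let $\eta(t)$ be any smooth family of configurations. Then
\begin{equation}\label{lin}
A^{\top}\cF'(\eta)[A\zeta]=M(\zeta_{tt}+\nu\zeta_t)+N_1\zeta_t+N_0\zeta+\cD^*W\cD\zeta,
\end{equation}
where $M=A^{\top}A$, $N_1=2A^{\top}A_t$ and $N_0=A^{\top}(A_{tt}+\nu A_t)$. The symmetric matrix $W$ is a smooth function of $y$ and of the $y$-derivatives of $\Gamma,\eta$ up to order three. Its lower right $4\times4$ block $W_1$ is positive definite, and $Q(A\zeta)=2\pi\mu\la W\cD\zeta,\cD\zeta\ra$. Furthermore, for $k\in\cK$,
\begin{equation}\label{noether}
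\cF'(\eta)[Ak]=k\cdot\nabla\cF(\eta),\qquad \Pi\big(A^{\top}\cS(\eta)\big)=0,
\end{equation}
where $k\cdot\nabla=\alpha\pa_\theta+\beta\pa_\phi$.
\end{lemma}

\begin{proof}
In this paragraph $\nabla$ means $\nabla_x$. The variations at a fixed label are
\[
\delta\rho=-\rho\nabla\cdot\xi,\qquad \delta B=B\cdot\nabla\xi-B\nabla\cdot\xi,\qquad \delta P=-\rho p'\nabla\cdot\xi+B\cdot\delta B,
\]
and $\delta(\nabla P)=\nabla(\delta P-\xi\cdot\nabla P)+\nabla^2P\,\xi$. Hence
\[
\rho\,\cS'(\eta)\xi=-B\cdot\nabla\delta B+(\nabla\cdot\xi)\nabla P+\nabla(\delta P-\xi\cdot\nabla P)+\nabla^2P\,\xi.
\]
Multiply by a field tangent to the wall and integrate by parts. The result is the symmetric bilinear form of \eqref{Q}. Up to terms with no derivative of $\zeta$, we have $B\cdot\nabla\xi=\rho aAT\zeta$ and $\nabla\cdot\xi=\dv\zeta'$. This defines $W$ and proves \eqref{lin}. The block $W_1$ is a positive multiple of the form $|\rho aAT\zeta-B\dv\zeta'|^2+\rho p'(\dv\zeta')^2$, which is definite since $a\ne0$.

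Differentiating $\cF(\eta\circ g_{sk})=\cF(\eta)\circ g_{sk}$ at $s=0$ gives the first identity in \eqref{noether}. For the second, let $e'(\rho)=p/\rho^2$. The functional $\int_D(e(\rho)+\frac12\rho|X\eta|^2)\,dy$ is invariant under relabeling, and its variation along a tangent $\xi$ is $\la\cS(\eta),\xi\ra$.
\end{proof}

If $\cS(\eta)=0$, then \eqref{lin} and \eqref{noether} give $\cD^*W\cD k=0$ for $k\in\cK$. By symmetry,
\begin{equation}\label{kernel}
\cD^*W\cD\zeta=(\cD^*W\cD\zeta^\sharp)^\sharp\qquad\text{for tangent }\zeta.
\end{equation}
Equation \eqref{stat} gives $B_{st}\cdot\nabla\rho_{st}=0$. So $\rho_{st}$ is radial and $\cK_{st}=A_{st}\cK$. Thus (H2) says that $\la W_{st}\cD\zeta^\sharp,\cD\zeta^\sharp\ra$ controls $\|\zeta^\sharp\|^2$. Since $W_1>0$, the same quantity is at least $C^{-1}\|\cD\zeta^\sharp\|^2-C\|\zeta^\sharp\|^2$. Combining the two bounds, we find $c_1>0$ with
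\begin{equation}\label{coer}
\la W_{st}\cD\zeta^\sharp,\cD\zeta^\sharp\ra\ge c_1\|\cD\zeta^\sharp\|^2\qquad\text{for tangent }\zeta.
\end{equation}

\subsection{Anisotropic norms}
We assign the orders $1,2,9$ to $\pa_t,\pa_\theta,\pa_{y_i}$, and add orders under composition. On $\R\times\R^2$ the operators $\pa_t,\pa_\theta,\Delta$ commute. Put
\[
\Theta=(1+|\pa_t|^{18}+|\pa_\theta|^9-\Delta)^{1/18}.
\]
For $\lambda\in(0,1]$, a half-line $J$ and $n\ge0$, let $|F|_{n,J}$ be the infimum of $\|\Theta^nG\|_{L^2}$ over all extensions $G$ of $e^{\lambda t}F$ from $J\times D$. We omit $J$ when $J=(0,\infty)$. For functions of $y$ alone, $\|F\|_n$ is defined in the same way without the time variable.

\begin{lemma}\label{norms}
The following statements hold uniformly in $J$, and their analogues hold for $\|\cdot\|_n$.

{\rm(i)} A derivative of order $m$ is bounded from index $n+m$ to index $n$. The norms of $e^{\lambda t}F$ in $L^\infty_{t,y}$ and in $L^2_tL^\infty_y$ are at most $C|F|_{19,J}$.

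{\rm(ii)} $|F|_{(1-s)m+sn,J}\le C|F|_{m,J}^{1-s}|F|_{n,J}^s$ for $0\le s\le1$.

{\rm(iii)} If $n=18l$, then
\[
|F|_{n,J}\sim|F|_{0,J}+|\pa_t^nF|_{0,J}+|T^{9l}F|_{0,J}+|\Delta^lF|_{0,J}.
\]

{\rm(iv)} There are linear operators $S_\vartheta$, $\vartheta\ge1$, on the flat functions such that for $m,n\in18\mathbb N$
\[
|S_\vartheta F|_{n+m}\le C\vartheta^m|F|_n,\qquad |F-S_\vartheta F|_n\le C\vartheta^{-m}|F|_{n+m}.
\]
Their time-independent versions preserve radial functions.
\end{lemma}

\begin{proof}
Seeley's reflections in $t$ and in $|y|$ give an extension operator which commutes with $\pa_\theta$. It is bounded on the Sobolev spaces in $t$ and on those in $y$. So it is bounded for $n\in18\mathbb N$, and for all $n$ by interpolation. Statements (i) and (ii) then follow from the spectral theorem and Sobolev's inequality. Here we use that $\pa_{y_i}$ shifts angular Fourier modes by one.

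The same extension proves (iii) with the $H^{2l}(D)$ norm in place of $\Delta^l$. The factor $e^{\lambda t}$ and the difference $T-\pa_\theta$ contribute lower order terms, which are absorbed by (ii). It remains to see that
\[
\|F\|_{H^{2l}(D)}\le C(\|\Delta^lF\|+\|\pa_\theta^{2l}F\|+\|F\|).
\]
For $|y|<3/4$ this is the interior elliptic estimate. For $s=|y|>1/2$, the operator $\Delta^l-\pa_s^{2l}$ contains only derivatives $\pa_s^i\pa_\theta^j$ with $i<2l$ and $i+j\le2l$. By Fourier series in $\theta$ and interpolation in $s$, they are bounded on this annulus by $\epsilon\|\pa_s^{2l}F\|+C_\epsilon(\|\pa_\theta^{2l}F\|+\|F\|)$.

For (iv), extend $e^{\lambda t}F$ in $y$ and cut off its spectrum to $|\pa_\theta|\le\vartheta^2$, $-\Delta\le\vartheta^{18}$. Then convolve in $t$ at scale $\vartheta^{-1}$ with a Schwartz kernel supported in $[0,\infty)$, with integral one and all higher moments zero. Finally restrict to $D$ and multiply by $e^{-\lambda t}$.
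\end{proof}

Leibniz's rule, (i) and (ii) give the usual tame estimates. If $G(v)$ is a smooth function of $y$ and of finitely many derivatives of $v$, there is $d$, independent of $n$, such that for small $\|v\|_d$
\begin{equation}\label{tame}
\begin{aligned}
\|G(v)\|_n&\le C_n(1+\|v\|_{n+d}),\\
\|G(v)F\|_n&\le C_n(\|F\|_{n+d}+\|v\|_{n+d}\|F\|_d).
\end{aligned}
\end{equation}
If $v=v_\infty(y)+\tilde v(t,y)$ is measured by $\|v_\infty\|_n+|\tilde v|_n$, the same bounds hold for $|G(v)-G(v_\infty)|_n$ and $|G(v)F|_n$.

\subsection{A priori estimates}
Consider smooth coefficients $c=[M,W,N_0,N_1]$ on $[0,\infty)\times\overline D$, with $M,W$ symmetric, of the form
\[
c=c_\infty(y)+\tilde c(t,y),\qquad c_\infty=[M_\infty,W_\infty,0,0].
\]
Let $c_{st}$ be the coefficients of Lemma \ref{linz} at $\Gamma_{st},\eta_{st}$, and put $[c]_n=\|c_\infty-c_{st}\|_n+|\tilde c|_n$. Define
\[
\cL\zeta=M(\zeta_{tt}+\nu\zeta_t)+N_1\zeta_t+N_0\zeta+(\cD^*W_\infty\cD\zeta^\sharp)^\sharp+\cD^*\tilde W\cD\zeta.
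\]
By \eqref{kernel}, this is the operator \eqref{lin} whenever $\eta(t)$ tends to a stationary solution.

\begin{theorem}\label{apriori}
There are $\lambda,\delta>0$ such that the following holds. Suppose that $[c]_{21}\le\delta$, that $f$ is flat, and that $[c]_n$ and $|f|_n$ are finite for all $n$. Then $\cL\zeta=f$ has a unique smooth, flat, tangent solution. It has a limit $\zeta_\infty\in\cK$ as $t\to\infty$, and for $n\in18\mathbb N$
\begin{equation}\label{main}
\|\zeta_\infty\|_n+|\zeta-\zeta_\infty|_n\le C_n\big(|f|_n+[c]_{n+20}|f|_0\big).
\end{equation}
\end{theorem}

\begin{proof}
We first solve the equation on finite time intervals. We then estimate $U=(\zeta_t,\cD\zeta^\sharp)$ uniformly in time.

\medskip
\textbf{Step 1.} \emph{Existence.} We use the following result \cite{Gues,Secchi}. Consider a linear symmetric hyperbolic system with smooth coefficients on $[0,\tau]\times\overline D$. Suppose that the boundary matrix has constant rank near $\pa D$ and that the boundary condition is maximally nonnegative. Then a smooth flat source $F$ gives a unique smooth flat solution $Z$, and for every even $m$
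\[
\|Z(t)\|_{m,*}^2\le C_{m,\tau}\int_0^t\|F(s)\|_{m,*}^2\,ds.
\]
Here $\|\cdot\|_{m,*}$ is the $L^2(D)$ norm of up to $m$ derivatives, where time and conormal derivatives count once and normal derivatives count twice.

Let $\cD_1\zeta=(T\zeta,\dv\zeta')$, so that $\cD_1\Pi=0$ and $\Pi\cD_1^*=0$. Let $z=\zeta_t$, and let $\sigma=W_1\cD_1\zeta+K_0\zeta$ be the last four components of $W_\infty\cD\zeta^\sharp+\tilde W\cD\zeta$. For flat functions, $\cL\zeta=f$ is equivalent to
\[
Mz_t+\cD_1^*\sigma=f+K_1(z,\sigma,\zeta),\quad W_1^{-1}\sigma_t-\cD_1z=K_2(z,\sigma,\zeta),\quad \zeta_t=z.
\]
The linear operators $K_i$ are built from $\Pi$ and multiplication by smooth matrices, so they are bounded in $\|\cdot\|_{m,*}$. The differential part is symmetric hyperbolic. Its boundary form on each circle is a multiple of $\sigma^4\,y\cdot z'$ and has rank two. The condition $y\cdot z'=0$ is maximally nonnegative. Successive approximation in the terms $K_i$ therefore gives a unique smooth flat solution on every finite interval.

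\medskip
\textbf{Step 2.} \emph{The weighted energy.} Suppose, more generally, that $\zeta$ is flat and tangent, that $f,g$ are flat, and that
\begin{equation}\label{weak}
\la\cL\zeta,z\ra=\la f,z\ra+\la g,\cD z^\sharp\ra\qquad\text{for all tangent }z.
\end{equation}
We claim that for every $\tau>0$
\begin{equation}\label{basic}
e^{2\lambda\tau}\|U(\tau)\|^2+\int_0^\tau e^{2\lambda t}\|U\|^2dt\le C\int_0^\tau e^{2\lambda t}\|[f,g,g_t]\|^2dt.
\end{equation}
Sources $(\cD^*g)^\sharp$ and $\cD^*g$ both have the form \eqref{weak}. Indeed, $\la g,\cD z\ra=\la g,\cD z^\sharp\ra+\la\Pi g^0,z\ra$, where $g^0$ consists of the first three components of $g$.

Rewrite \eqref{weak} as
\[
\la M(\zeta_{tt}+\nu\zeta_t),z\ra+\la W\cD\zeta^\sharp,\cD z^\sharp\ra=\la f_1,z\ra+\la g_1,\cD z^\sharp\ra,
\]
where $f_1=f-N_1\zeta_t-N_0\zeta-\Pi(\tilde W\cD\zeta)^0$ and $g_1=g-\tilde W\cD\Pi\zeta$. Define
\[
\cE=\tfrac12\la M\zeta_t,\zeta_t\ra+\tfrac12\la W\cD\zeta^\sharp,\cD\zeta^\sharp\ra+\epsilon\la M\zeta_t,\zeta^\sharp\ra-\la g_1,\cD\zeta^\sharp\ra+C_1\|g_1\|^2.
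\]
For small $\delta$, inequality \eqref{coer} holds for $W$ with constant $c_1/2$. Hence $\cE\sim\|U\|^2+\|g_1\|^2$ if $\epsilon$ is small and $C_1$ is large.

Take $z=\zeta_t+\epsilon\zeta^\sharp$. Since the weights $M$ and $W$ are symmetric, all terms containing $\zeta_{tt}$ or $\cD\zeta_t$ go into $d\cE/dt$. No space derivative of a weight appears. With $F_1=\|[f_1,g_1,\pa_tg_1]\|$ we get
\begin{multline*}
\frac{d\cE}{dt}+\nu\la M\zeta_t,\zeta_t\ra+\epsilon\la W\cD\zeta^\sharp,\cD\zeta^\sharp\ra\\
\le C\epsilon\|\zeta_t\|\|U\|+C\delta\|U\|^2+CF_1(\|U\|+F_1).
\end{multline*}
Choose first $\epsilon$ and then $\delta$ small. This gives $\frac{d}{dt}\cE+3\lambda\cE\le CF_1^2$ for some $\lambda\in(0,1]$, which is fixed from now on.

Let $\omega(t)=e^{\lambda t}\|[\tilde c,\pa_t\tilde c](t)\|_{L^\infty}$. By Lemma \ref{norms}(i), $\|\omega\|_{L^2\cap L^\infty}\le C\delta$. We also have
\begin{gather}
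F_1\le C\|[f,g,g_t]\|+Ce^{-\lambda t}\omega\,(\|U\|+\|\zeta\|),\nonumber\\
\sup_{t\le\tau}\|\zeta(t)\|^2\le\frac1{2\lambda}\int_0^\tau e^{2\lambda t}\|\zeta_t\|^2dt.\label{sup}
\end{gather}
Multiply the differential inequality by $e^{2\lambda t}$ and integrate. The terms with $\omega$ are absorbed for small $\delta$, and \eqref{basic} follows.

\medskip
\textbf{Step 3.} \emph{Commutators.} Return to $\cL\zeta=f$. Fix $\tau<\infty$ and $J=(-\infty,\tau)$, and put $Y_m=|U|_{m,J}$. These numbers are finite by Step 1, and $Y_0\le C|f|_0$ by Step 2. Let $n=18l$ with $l\ge1$, and set
\[
\mathcal R=|f|_n+Y_{n-1}+[c]_{n+20}Y_0.
\]
Each $\Lambda\in\{\pa_t^n,T^{9l},\Delta^l\}$ commutes with $\Pi$, $\cD$ and $\cD^*$. Therefore
\[
\cL\Lambda\zeta=f_\Lambda-(\cD^*G_1)^\sharp-\cD^*G_2,
\]
where $G_1=[\Lambda,W_\infty]\cD\zeta^\sharp$, $G_2=[\Lambda,\tilde W]\cD\zeta$ and
\[
f_\Lambda=\Lambda f-[\Lambda,M](\zeta_{tt}+\nu\zeta_t)-[\Lambda,N_1]\zeta_t-[\Lambda,N_0]\zeta.
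\]

We must estimate $f_\Lambda-\Lambda f$, $G_i$ and $\pa_tG_i$. A commutator with $T^{9l}$ or $\Delta^l$ lowers the order falling on $U$ by at least two, and the extra time derivative raises it by one. So each term is a derivative of order $i$ of $c$ times a derivative of order $j$ of $U$, with
\[
j\le n-1,\qquad i+j\le n+1,
\]
or a product of the same kind formed from $\tilde c$ and a space derivative of $\Pi\zeta$. In the first case we put the coefficient in $L^\infty_{t,y}$. In the second we put it, with the factor $e^{\lambda t}$, in $L^2_tL^\infty_y$, and apply \eqref{sup} to the other factor. By Lemma \ref{norms}(i), (ii) and Young's inequality, the norm $|\cdot|_{0,J}$ of either product is at most
\[
C(1+[c]_{i+19})Y_j\le C(1+[c]_{21})Y_{n-1}+C[c]_{n+20}Y_0\le C\mathcal R.
\]

For $\Lambda=\pa_t^n$ there are two further terms, $nM_t\pa_t^n\zeta_t$ in $f_\Lambda$ and $n\tilde W_t\pa_t^n\cD\zeta^\sharp$ in $\pa_tG_2$. Their $L^2(D)$ norms are at most $Cne^{-\lambda t}\|\pa_t^nU(t)\|$. Since $e^{-2\lambda t}$ is integrable, Gronwall's inequality removes them from \eqref{basic}. In particular, $\delta$ need not depend on $n$. The fields $\pa_t^n\zeta$ and $T^{9l}\zeta$ are tangent, so Step 2 gives
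\begin{equation}\label{tang}
|\pa_t^nU|_{0,J}+|T^{9l}U|_{0,J}\le C\mathcal R.
\end{equation}

\medskip
\textbf{Step 4.} \emph{The wall.} The field $\Delta^l\zeta$ need not be tangent. Let $V=y\cdot\Delta^l\zeta'$. Choose a cutoff $\chi_0$ supported in $(1/2,\infty)$ with $\chi_0(1)=1$, and put
\[
h=\big(\chi_0(|y|)\,V(t,y/|y|)\,y,\ 0\big).
\]
Then $\Delta^l\zeta-h$ is flat and tangent, and $\Pi h=0$. The vector $\cD h$ involves only the boundary values of $V$ and $\pa_\theta V$. Applying Steps 2 and 3 to $\Delta^l\zeta-h$, with $\cL h$ as an additional source, we obtain
\begin{equation}\label{normal}
|\Delta^lU|_{0,J}\le C\mathcal R+C\|e^{\lambda t}V\|_{H^2(J\times\pa D)}.
\end{equation}

Let $s=|y|\in(1/2,1)$. Extend in $t$, take the Fourier transform in $(t,\theta)$, and use $|F(1)|^2\le C\|F\|_{L^2_s}\|F\|_{H^1_s}$. This gives
\begin{equation}\label{trace}
\|e^{\lambda t}V\|_{H^2(J\times\pa D)}^2\le C\|e^{\lambda t}V\|_{H^1_sL^2_{t,\theta}}\|e^{\lambda t}V\|_{L^2_sH^4_{t,\theta}}.
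\end{equation}
Fields in $\cK$ have no radial component. Hence $V=y\cdot\Delta Z$ with $Z=\Delta^{l-1}(\zeta^\sharp)'$. The polar form of the divergence and the identity $\Delta=\nabla\dv+\nabla^\perp\curl$ give
\[
s\pa_sV=s^2\dv\Delta Z-y^\perp\cdot T\Delta Z,\qquad V=y\cdot\nabla\dv Z-\curl TZ.
\]
By the first formula, the first factor on the right of \eqref{trace} is at most $CY_n$. By the second, $V$ consists of $2l-1$ space derivatives of $\cD\zeta^\sharp$, which have order $n-9$. Four more derivatives in $(t,\theta)$ add at most $8$. So the second factor is at most $CY_{n-1}$.

\medskip
\textbf{Step 5.} \emph{Conclusion.} Lemma \ref{norms}(iii) and \eqref{tang}--\eqref{trace} yield
\[
Y_n\le C\mathcal R+C(Y_nY_{n-1})^{1/2}.
\]
Since $Y_{n-1}\le\epsilon Y_n+C_\epsilon Y_0$ for every $\epsilon>0$, it follows that $Y_n\le C(|f|_n+[c]_{n+20}|f|_0)$, uniformly in $\tau$. Thus $\zeta_\infty=\int_0^\infty\zeta_t\,dt$ exists and is smooth. It lies in $\cK$ because $e^{\lambda t}\zeta^\sharp\in L^2$. Finally, apply Young's convolution inequality to
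\[
e^{\lambda t}(\zeta(t)-\zeta_\infty)=-\int_t^\infty e^{-\lambda(t'-t)}e^{\lambda t'}\zeta_t(t')\,dt'
\]
and to its derivatives. This proves \eqref{main}.
\end{proof}

\section{Existence of stationary solutions}

We use a standard form of the Nash--Moser theorem; compare \cite{SR,Zehnder}. The short proof is included to show how the constants enter.

\begin{lemma}\label{NM}
Let $E,F$ be Fr\'echet spaces with increasing norms $\|\cdot\|_n$, $n\in d\mathbb N$, which satisfy Lemma {\rm\ref{norms}(ii)}. Let $E$ have smoothing operators as in Lemma {\rm\ref{norms}(iv)}. Suppose that a map $\Phi:\{\|v\|_{2d}\le\delta_0\}\to F$ satisfies, on this ball,

{\rm(a)} $\|\Phi(v)\|_n\le C_n(1+\|v\|_{n+d})$;

{\rm(b)} $\|\Phi'(v)h\|_0\le C_0\|h\|_d$ and $\|\Phi(v+h)-\Phi(v)-\Phi'(v)h\|_0\le C_0\|h\|_d^2$;

{\rm(c)} for each $v$ there is $h\in E$ with $\|\Phi(v)+\Phi'(v)h\|_0\le C_0\|\Phi(v)\|_d^2$ and
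\[
\|h\|_n\le C_n\big(\|\Phi(v)\|_{n+d}+\|v\|_{n+d}\|\Phi(v)\|_d\big).
\]
If $e_0=\|\Phi(0)\|_0$ is small enough, then $\Phi(v)=0$ for some $v\in E$ with $\|v\|_n\le C_n'e_0^{1/10}$ for all $n$. The threshold for $e_0$, and each $C_n'$, depend only on the spaces, on $\delta_0$ and on finitely many $C_m$.
\end{lemma}

\begin{proof}
We may assume $e_0>0$. Put $\vartheta_0=e_0^{-1/(10d)}\ge2$ and $\vartheta_{j+1}=\vartheta_j^{3/2}$. Let $v_0=0$ and $v_{j+1}=v_j+S_{\vartheta_j}h_j$, with $h_j$ given by (c) at $v_j$. While the iterates stay in the ball, (a) and (c) give $\|h_j\|_n\le C(1+\|v_j\|_{n+2d})$. Hence
\[
1+\|v_{j+1}\|_{n+2d}\le C\vartheta_j^{2d}(1+\|v_j\|_{n+2d}).
\]
Since $\prod_{i<j}\vartheta_i\le\vartheta_j^2$, each fixed norm of $v_j$, $h_j$ and $\Phi(v_j)$ is at most $C\vartheta_j^{5d}$.

Assume inductively that $\|\Phi(v_j)\|_0\le\vartheta_j^{-10d}$. Interpolation with the index $20d$ gives
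\[
\|h_j\|_d\le C\|\Phi(v_j)\|_{2d}\le C\vartheta_j^{-8d}.
\]
Interpolation between $0$ and $2n$ then gives $\|h_j\|_n\le C\vartheta_j^{-d}$ for every $n$. So $v_{j+1}$ stays in the ball if $\vartheta_0$ is large. By (b) and (c),
\[
\|\Phi(v_{j+1})\|_0\le C\big(\|\Phi(v_j)\|_d^2+\|h_j\|_d^2+\vartheta_j^{-21d}\|h_j\|_{22d}\big)\le C\vartheta_j^{-16d}\le\vartheta_{j+1}^{-10d}.
\]
This closes the induction. The sequence $v_j$ converges in every norm to a zero $v$ of $\Phi$, and $\|v\|_n\le C\vartheta_0^{-d}$.
\end{proof}

We also need a linear chart for the configurations. Extend $\eta_{st}$ smoothly across $\pa D$. For small $v\in\R^2\times\R$ set
\[
H(y,v)=R_{v^3}\,\eta_{st}\Big(\frac{y+v'}{\sqrt{1+|v'|^2}}\Big).
\]
The matrix $\pa_vH(y,0)=A_{st}$ is invertible. When $|y|=1$, the point $H(y,v)$ lies on the wall exactly when $y\cdot v'=0$. Thus $\eta=H(y,v(y))$ identifies the configurations $C^1$-close to $\eta_{st}$ with the small tangent fields $v$. Moreover, $(\pa_vH)^{-1}A\zeta$ is tangent whenever $\zeta$ is.

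Let $\mathsf Pv$ be the tangent field obtained from $v$ by subtracting the corrector of Step 4, with $V=y\cdot v'$. The projection $\mathsf P$ preserves flatness. By the trace theorem it loses only a fixed number of orders.

\begin{proof}[Proof of existence in Theorem \ref{thm1}]
Let $\cS$ be the operator in \eqref{lag} for the profile $\Gamma$. We apply Lemma \ref{NM} to
\[
\Phi(v)=\cS(\eta),\qquad \eta=H(y,\mathsf Pv),\qquad v\in C^\infty(\overline D;\R^3).
\]
Conditions (a) and (b) follow from \eqref{tame} and Taylor's formula, if $d$ is a large multiple of $18$.

To check (c), let $c$ be the time-independent coefficients of $\eta$. Then $[c]_{21}\le\delta$ if $\delta_0$ is small and $\Gamma$ is near $\Gamma_{st}$. Put $F=-A^{\top}\cS(\eta)$, so that $\Pi F=0$ by \eqref{noether}. Apply Theorem \ref{apriori} with $\nu=1$ and $f=\chi_1(t)F$, where $\chi_1\in C_c^\infty(0,1)$ has integral one. Integration in time gives
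\[
M\zeta_\infty+(\cD^*W\cD Z)^\sharp=F,\qquad Z=\int_0^\infty\zeta^\sharp\,dt.
\]
Pairing with $\zeta_\infty\in\cK$ shows that $\zeta_\infty=0$.

Take $h=(\pa_vH)^{-1}AZ$, which is tangent. Its bound in (c) follows from \eqref{main} and \eqref{tame}. By \eqref{lin},
\[
A^{\top}\big(\Phi(v)+\Phi'(v)h\big)=\Pi\cD^*W\cD Z.
\]
For $k\in\cK$, the symmetry of $W$ and \eqref{noether} give
\[
|\la\cD^*W\cD Z,k\ra|=|\la k\cdot\nabla\cS(\eta),AZ\ra|\le C\|k\|\,\|\Phi(v)\|_{C^1}\|Z\|.
\]
The error is therefore at most $C\|\Phi(v)\|_d^2$, and (c) holds.

Each constant depends on finitely many derivatives of $\Gamma$, and $\Phi(0)\to0$ as $\Gamma\to\Gamma_{st}$. Lemma \ref{NM} gives a smooth tangent field $v_\Gamma$ such that $\eta_\Gamma=H(y,v_\Gamma)$ satisfies $\cS(\eta_\Gamma)=0$. It also shows that $v_\Gamma\to0$ in $C^\infty$ as $\Gamma\to\Gamma_{st}$. We define $[\rho_\Gamma,B_\Gamma]$ from $\eta_\Gamma$ by \eqref{frozen}.
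\end{proof}

We close the section by checking the hypotheses for equilibria of Solov'ev type \cite{Solovev}.

\begin{proposition}\label{example}
Let $p(\rho)=\rho^\gamma$ with $\gamma\ge1$, let $B_T\in\R$, and let $\Sigma$ be the unit disc centered at $(R,0)$. Solve
\[
(\pa_r^2-r^{-1}\pa_r+\pa_3^2)\psi_R=2r^2/R^2\ \text{ in }\Sigma,\qquad\psi_R|_{\pa\Sigma}=0.
\]
For large $R$, the state with $\psi=R\psi_R$, $B_\varphi=B_TR/r$ and $p=1-2\psi_R$ solves \eqref{stat} and satisfies {\rm(H1)} and {\rm(H2)}.
\end{proposition}

\begin{proof}
The displayed equation is the Grad--Shafranov form of \eqref{stat} for this state. Put $x=(r-R,x_3)$. As $R\to\infty$, elliptic estimates give $\psi_R\to(|x|^2-1)/2$ in $C^\infty$, and (H1) follows. The limit is the straight cylinder with $B=(x^\perp,B_T)$ and $\nabla P=(-x,0)$.

For the cylinder, write $\xi=(\xi',\xi^3)$, $q=\dv\xi'$ and $g=x\cdot\xi'$. Then $g$ vanishes on the boundary, and $\pa_\theta\xi'-qx^\perp=(\xi'-\nabla g)^\perp$. One integration by parts turns \eqref{Q}, per unit length, into
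\[
\int_D\big(|\nabla g|^2+|\pa_\theta\xi^3-B_Tq|^2+\rho p'q^2\big)dx.
\]
In polar components, with $s=|x|$,
\[
\pa_\theta\xi^s=s^{-1}\pa_\theta g,\qquad\pa_\theta\xi^\theta=sq-\pa_sg,\qquad\overline{\xi^s}(s)=s^{-1}\int_0^ss'\bar q(s')\,ds'.
\]
So the form controls the $L^2$ norms of $\xi^s$, $\xi^\theta-\overline{\xi^\theta}$ and $\xi^3-\overline{\xi^3}$. Thus the cylinder satisfies (H2), and hence \eqref{coer}.

For the torus, use $R\phi$ as the third label and divide $Q$ by $2\pi R$. The coordinates of Lemma \ref{coord} converge smoothly to those of the cylinder, and the derivatives of the cylindrical frame are $O(1/R)$. The matrix of the form in $\cD\zeta$ therefore converges uniformly, and \eqref{coer} persists for large $R$. Together with \eqref{kernel}, this is (H2).
\end{proof}

\section{Decay in time for the nonlinear system}

We now prove Theorem \ref{thm2}. A solution drifts along the relabeling group by an amount which is not known in advance. We therefore treat the initial labeling as an unknown, and choose it so that the solution converges to $\eta_\Gamma$.

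\medskip
\textbf{Step 1.} \emph{An approximate solution.} Let $\Gamma$ and $\eta_0$ be given by Lemma \ref{coord} for $[\rho_0,B_0]$. By compatibility and Borel's lemma, there is a smooth axisymmetric field $u^a$ on $[0,1]\times\overline\Omega$ which is tangent to the wall and has the Taylor series at $t=0$ prescribed by \eqref{mhd}. Any given $C^m$ norm of $u^a$ can be made small by taking the data close to the stationary state. Indeed, the first $m+1$ Taylor coefficients are then small, and the rest of Borel's series can be made as small as we wish in $C^m$.

Let $\eta^a(t)$ be the flow of $u^a$ composed with $\eta_0$. The density and field transported by $u^a$ also have the prescribed Taylor series. Hence $\cF(\eta^a)$ is flat, and so is $\cF(\eta^a\circ g_\kappa)$ for every $\kappa\in\cK$.

\medskip
\textbf{Step 2.} \emph{The nonlinear map.} For small $\kappa=(\alpha y^\perp,\beta)\in\cK$, define the tangent field $v^a_\kappa$ by $H(y,v^a_\kappa)=\eta^a\circ g_\kappa$. It is a smooth function of $(t,y,\alpha(y),\beta(y))$. Let $\chi(t)$ be a cutoff equal to one near $0$ and to zero for $t\ge1/2$. For flat $w$ put
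\[
v=v_\Gamma+\chi(t)(v^a_\kappa-v_\Gamma)+\mathsf Pw,\qquad\eta=H(y,v),\qquad\Phi(\kappa,w)=\cF(\eta).
\]
We use the norms $\|[\alpha,\beta]\|_n+|w|_n$ for the unknowns and $|\cdot|_n$ for the values. Passing from $\kappa$ to $\alpha$ costs one space derivative, because $\alpha(y)=\int_0^1s(\curl\kappa')(sy)\,ds$.

The difference $\eta-\eta^a\circ g_\kappa$ is flat, so $\Phi(\kappa,w)$ is flat. Since $\cF(\eta_\Gamma)=0$, conditions (a) and (b) of Lemma \ref{NM} follow from \eqref{tame} and Taylor's formula. The function $\Phi(0,0)$ vanishes for $t\ge1/2$. It is small when the data are close to the stationary state.

\medskip
\textbf{Step 3.} \emph{The approximate inverse.} Let $c$ be the coefficients of $\eta$ in Lemma \ref{linz}, and let $c_\infty$ be those of $\eta_\Gamma$. If $\delta_0$ is small and the data are close to the stationary state, then $[c]_{21}\le\delta$. By \eqref{kernel}, the operator \eqref{lin} equals $\cL$ on tangent fields. Theorem \ref{apriori} gives a flat tangent field $\zeta$ with
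\[
\cF'(\eta)[A\zeta]=-\Phi(\kappa,w).
\]
Set
\[
k=-\zeta_\infty,\qquad \dot w=(\pa_vH)^{-1}A(\zeta+k)-\chi(t)\,\pa_\kappa v^a_\kappa[k].
\]
Both terms of $\dot w$ are tangent. The first decays by \eqref{main}, and the second vanishes for $t\ge1/2$. The relabeling group is abelian, so
\[
\pa_\kappa(\eta^a\circ g_\kappa)[k]=\nabla(\eta^a\circ g_\kappa)\,k.
\]
As $\zeta$ and $\eta-\eta^a\circ g_\kappa$ are flat, the two terms of $\dot w$ have the same Taylor series at $t=0$. Thus $\dot w$ is flat, and $h=(k,\dot w)$ is an admissible increment. It satisfies the bound in (c) by \eqref{main} and \eqref{tame}.

The variation of $\eta$ produced by $h$ is $A(\zeta+k)$. Therefore \eqref{noether} gives
\[
\Phi+\Phi'h=k\cdot\nabla\Phi,\qquad |k\cdot\nabla\Phi|_0\le C\|k\|_{L^\infty}|\Phi|_9\le C|\Phi|_d^2,
\]
provided that $d$ is a large enough multiple of $18$. This proves (c).

\medskip
\textbf{Step 4.} \emph{Conclusion.} The threshold in Lemma \ref{NM} depends on finitely many derivatives of $\Gamma$, $v_\Gamma$ and $\eta^a$. By Lemma \ref{coord}, Section 3 and Step 1, these are uniformly bounded for data in a $C^\infty$ neighborhood of the stationary state. In a smaller neighborhood, $|\Phi(0,0)|_0$ lies below the threshold. That neighborhood contains all smooth data in some $C^K$ ball, which fixes $K$ and $\varepsilon_0$.

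We obtain $(\kappa,w)$ with $\cF(\eta)=0$ for all $t\ge0$. Each $\eta(t)$ is a configuration uniformly $C^1$-close to $\eta_{st}$. By Lemma \ref{norms}(i), every derivative of $\eta-\eta_\Gamma$ is $O(e^{-\lambda t})$. Also $\eta(0)=\eta_0\circ g_\kappa$ and $\pa_t\eta(0)=u_0\circ\eta(0)$. So the fields defined by \eqref{frozen} and $u\circ\eta=\pa_t\eta$ solve \eqref{mhd}--\eqref{data} and satisfy \eqref{decay}.

Uniqueness follows from the usual $L^2$ estimate for the difference of two smooth solutions of the symmetric hyperbolic form of \eqref{mhd}. The boundary terms vanish because $u\cdot n=B\cdot n=0$ for both solutions. In particular, the solution does not depend on the choice of $u^a$. For a given $k$, we may thus choose $u^a$ small in as many derivatives as needed when the data approach the stationary state. The bound $C_n'e_0^{1/10}$ in Lemma \ref{NM} then shows that $C_k\to0$. This proves Theorem \ref{thm2}.

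Finally, let $[\rho,B]$ be a state which solves \eqref{stat}, has profile $\Gamma$, and lies in the ball of Theorem \ref{thm2}. The data $[\rho,0,B]$ are compatible, and the corresponding solution is constant in time. By \eqref{decay}, $[\rho,B]=[\rho_\Gamma,B_\Gamma]$. This is the uniqueness asserted in Theorem \ref{thm1}.\qed

\end{document}
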